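\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\trop}{\operatorname{trop}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{Definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{Assumption}[thm]{Assumption}

\title{Constructing Lagrangian torus fibrations\\ over dual complexes}
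\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We follow a toric moment map along the symplectic parallel transport of a degenerating family. Under a transversality assumption, it converges to a Lagrangian torus fibration whose fibres are skeleta of initial degenerations. This has the following consequences, in all dimensions:
\begin{itemize}
\item The symplectic completion of every smooth affine variety has a Lagrangian torus fibration over the cone on the dual complex of a normal crossing compactification.
\item The smooth fibre of every projective semistable degeneration has a Lagrangian torus fibration over a complex which retracts onto the dual complex of the central fibre.
\item Every sch\"on subvariety of an algebraic torus has a Lagrangian torus fibration over the complex parametrising its tropical variety. This includes all pairs-of-pants, complements of hyperplane arrangements and \(M_{0,n}\).
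\end{itemize}
\end{abstract}

\section{Introduction}

The Strominger--Yau--Zaslow picture \cite{SYZ}, as refined by Kontsevich and Soibelman \cite{KS}, predicts that a Calabi--Yau manifold near a maximal degeneration is fibred by Lagrangian tori over a dual complex. Dual complexes are not special to Calabi--Yau geometry. Every semistable degeneration has one, and so does every normal crossing compactification of an affine variety. Mikhalkin \cite{Mi} showed that hypersurfaces of any degree map to such complexes with tori as general fibres. One would like to know how generally these maps can be made Lagrangian.

Evans and Mauri \cite{EM} proposed a method for affine varieties: fibre the contact link at infinity, and cone the fibration off using the Liouville flow. They carried this out for the 4-dimensional pair-of-pants and for the negative vertex. In general they met an obstacle. Their lift of a Lagrangian from a boundary stratum to the link requires the curvature of the normal bundle to vanish along it, compatibly across all strata \cite[Section 2.4]{EM}.

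In this paper we construct the fibrations in general, without gluing. The idea is easiest to see for a smooth closed subvariety \(W\subset(\CC^*)^N\) with the flat K\"ahler form. Let \(\varphi_\tau\) be its Liouville flow, the gradient flow of \(\frac12|\Log|^2\). The radial vector field of the torus is tangent to \(W\) up to a bounded error, so the limit
\begin{equation}\label{eq:idea}
F(x)=\lim_{\tau\to\infty}e^{-\tau}\Log\varphi_\tau(x)
\end{equation}
exists. It crushes the amoeba onto the tropical variety. Since the flow dilates the symplectic form, the Poisson brackets between the components die in the limit. For a family, the Liouville flow becomes symplectic parallel transport and \(\Log\) becomes a moment map. The general statement is Theorem \ref{thm:main}, and we apply it in three ways:
\begin{itemize}
\item We fibre every sch\"on very affine variety, with its flat K\"ahler form, over its tropicalisation (Theorem \ref{thm:schon}).
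\item We fibre every smooth affine variety over the cone on a dual boundary complex, with a Lagrangian skeleton over the cone point (Theorem \ref{thm:affine}). This is the structure sought in \cite{EM}.
\item We fibre the whole of the smooth fibre of any projective semistable degeneration, with no condition on the canonical class (Theorem \ref{thm:proj}). This covers varieties of general type, an application anticipated in \cite{EM} for surfaces.
\end{itemize}
In each case, the fibre over a point of a \(d\)-dimensional cell is a \(T^d\)-bundle over the skeleton of an open stratum.

The closest general result known to us is due to Fern\'andez de Bobadilla and Pe\l ka \cite{FP}. They construct Lagrangian tori in a K\"ahler degeneration over the \(n\)- and \((n-1)\)-dimensional faces of the dual complex, where \(n\) is the dimension of the fibre. Their fibration is defined on part of the fibre only. Ruddat and Zharkov \cite{RZ} study torus fibrations over integral affine manifolds with singularities, and we understand that a Lagrangian version for Calabi--Yau hypersurfaces has been announced by Mak, Matessi, Ruddat and Zharkov.

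Several ingredients come from elsewhere. The use of parallel transport to produce Lagrangian fibrations is due to Ruan \cite{Ru}, and was developed for toric degenerations by Harada and Kaveh \cite{HK}. The use of a Liouville flow goes back to Biran \cite{Bi}. Our K\"ahler forms are a variant of those of Baier, Florentino, Mour\~ao and Nunes \cite{BFMN}, for which the moment images of hypersurfaces converge to tropical amoebas. For hypersurfaces, local product models like ours are usually obtained by deforming the equation \cite{Mi,Ab,GS,Zh}. We obtain them instead by Cook's method from scattering theory \cite{RS}.

Our fibres are not claimed to be special, and the discriminant locus usually has codimension one. For a Calabi--Yau degeneration our base is larger than the essential skeleton, so these results do not prove the SYZ conjecture itself.

\subsection{Outline}
\begin{itemize}
\item In Section \ref{sct:setup}, we fix the setting and state the main theorem.
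\item In Section \ref{sct:examples}, we deduce the three applications.
\item In Section \ref{sct:limit}, we construct the fibration as a limit.
\item In Section \ref{sct:local}, we identify its fibres and prove the main theorem.
\item In Appendix \ref{app}, we prove a genericity lemma for Liouville forms.
\end{itemize}

\section{Definitions and setup}\label{sct:setup}

\subsection{Lagrangian torus fibrations}

We use the definition of \cite[Sections 2.1--2.2]{EM}. A space is \emph{stratified} if it is filtered by closed subsets \(B_d\) such that each \(B_d\setminus B_{d-1}\) is a smooth \(d\)-manifold.

\begin{Definition}[Lagrangian torus fibration]
A \emph{Lagrangian torus fibration} on a symplectic \(2n\)-manifold is a proper continuous map, with connected fibres, to an \(n\)-dimensional stratified space. Over the top stratum it must be a smooth submersion with Lagrangian fibres. Every other fibre must be stratified by isotropic submanifolds.
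\end{Definition}

The \emph{skeleton} of a Liouville form with complete flow is the set of points whose forward trajectory is relatively compact. We write \(d^c\psi=-d\psi\circ J\), so the Liouville field of \(d^c\psi\) is \(\nabla\psi\).

\subsection{Toric K\"ahler forms}

Let \(\Lambda\) be a lattice, and give \(V=\Lambda\otimes\RR\) a Euclidean inner product. We write points of \(T=\Lambda\otimes\CC^*\) as \(z=\exp(\rho+i\theta)\), so that \(\rho=\Log z\). Characters of \(T\) are written \(z^\xi\), with \(\xi\in V\). We fix a polyhedron
\[P=\{\mu\in V\ :\ \langle\mu,n_k\rangle+R_k\geq0\text{ for all }k\}\]
and its toric variety \(M\supset T\), of one of three kinds:
\begin{itemize}
\item[(i)] \(P=V\) and \(M=T\).
\item[(ii)] \(\Lambda=\ZZ^N\), \(P=\RR^N_{\geq0}\) and \(M=\CC^N\).
\item[(iii)] \(\Lambda=\ZZ^{N+1}/\ZZ(1,\ldots,1)\), \(V=\{\sum\mu_k=0\}\subset\RR^{N+1}\), \(P=\{\mu_k\geq-R\}\) and \(M=\mathbb{CP}^N\).
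\end{itemize}
In (ii) and (iii) the inner product is the standard one, and \(n_k\) is the image of the \(k\)th basis vector.

Let \(\pi\colon V\to P\) be the nearest point projection. Every \(q\in V\) is uniquely of the form
\[q=\pi(q)-\sum_kc_k(q)n_k,\]
where \(c_k(q)\geq0\), and \(c_k(q)=0\) unless \(\pi(q)\) lies on the \(k\)th facet. The maps \(\pi\) and \(c_k\) are continuous and piecewise affine.

Fix a smooth nondecreasing function \(\chi\) on \((0,\infty)\), equal to \(\frac12\log x\) for \(x\leq\frac12\) and to \(0\) for \(x\geq1\). For \(s>0\) and \(m\) in the interior of \(sP\), put
\begin{equation}\label{eq:rho}
\rho=m+\sum_k\chi(\ell_k)n_k,\qquad \ell_k=\langle m,n_k\rangle+sR_k.
\end{equation}
This is the gradient of a strictly convex function with Guillemin's boundary behaviour. By \cite{Gu,Abr}, it is a diffeomorphism onto \(V\), and \(dm\wedge d\theta\) extends to a K\"ahler form on \(M\) with moment map \(m\colon M\to sP\). The metric is
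\[g_s=\langle A^{-1}d\rho,d\rho\rangle+\langle A^{-1}d\theta,d\theta\rangle,\qquad A=\frac{\partial\rho}{\partial m}=I+\sum_k\chi'(\ell_k)\,n_k\otimes n_k.\]
Lengths of vectors on \(M\) are measured in \(g_s\). We also put
\[\mu=m/s\in P,\qquad\omega_s=d\mu\wedge d\theta,\qquad\tau=\log s.\]
From now on \(s\) is large, and \(O(1)\) denotes a bound independent of \(s\) and of the point.

\begin{lem}\label{lma:toric}
\begin{itemize}
\item[(a)] For every tangent vector \(\eta\) to \(M\) we have \(|dm(\eta)|\leq|\eta|\). The vector \(q\,\partial_\rho+q'\partial_\theta\) has length at most \(|q|+|q'|\), and \((\rho-m)\partial_\rho\) has length \(O(1)\).
\item[(b)] We have \(m=s\pi(\rho/s)+O(1)\) and \(-\chi(\ell_k)=sc_k(\rho/s)+O(1)\).
\end{itemize}
\end{lem}
\begin{proof}
The first two claims in (a) hold because \(A\geq I\). For the third, \(\langle A^{-1}n_k,n_k\rangle\leq1/\chi'(\ell_k)=2\ell_k\) when \(\ell_k\leq\frac12\), and \(\sqrt{x}\log x\) is bounded near \(0\).

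For (b), choose \(m'\in sP\) within bounded distance of \(m\), lying on every facet for which \(\ell_k<1\). The point \(\rho'=m'+\sum\chi(\ell_k)n_k\) satisfies \(s\pi(\rho'/s)=m'\) and \(sc_k(\rho'/s)=-\chi(\ell_k)\). Now use \(\rho-\rho'=O(1)\) and the fact that \(\pi\) and \(c_k\) are Lipschitz.
\end{proof}

\subsection{Degenerations and their dual complexes}

\begin{Definition}[Degeneration]
A \emph{degeneration} in \(M\) consists of:
\begin{itemize}
\item a proper holomorphic map \(t\colon\cX\to\Delta\) from a complex \((n+1)\)-manifold to a disc, with reduced central fibre \(\cX_0\);
\item a simple normal crossing divisor \(\cD=\bigcup D_j\) containing \(\cX_0\);
\item a holomorphic map \(z\colon\cX\setminus\cD\to T\) whose characters are meromorphic on \(\cX\);
\item for each facet \(k\) of \(P\), a smooth divisor \(H_k\subset\cD\) with no component in \(\cX_0\), along which each \(z^\xi\) vanishes to order \(\langle\xi,n_k\rangle\).
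\end{itemize}
Components of \(\cX_0\) are called \emph{vertical}. Let \(Y\) be the union of the components of \(\cD\) which are not vertical and lie in no \(H_k\). We write \(X_s\) for the fibre of \(\cX\setminus Y\) over \(t=e^{-s}\).
\end{Definition}

We shrink \(\Delta\) freely. We can then cover \(\cX\) by finitely many small charts \((w,y)\), centred at points of \(\cX_0\), in which \(|w_j|<1\), \(\cD=\{\prod w_j=0\}\) and
\begin{equation}\label{eq:chart}
t=\prod_jw_j^{e_j},\qquad\log z=-\sum_ja_j\log w_j+f(w,y).
\end{equation}
Here \(e_j\in\{0,1\}\) and \(a_j\in\Lambda\) depend only on \(D_j\), and \(f\) is holomorphic with bounded derivatives. For a component of \(H_k\) we have \(a_j=-n_k\).

A \emph{stratum} \(D_\sigma\) is a connected component of an intersection \(\bigcap_{j\in J_\sigma}D_j\) contained in \(\cX_0\). Removing the other components of \(\cD\) gives the \emph{open stratum} \(W_\sigma\).

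\begin{Definition}[The base]
To \(D_\sigma\) attach the cell \(\sigma=\{v\in\RR_{\geq0}^{J_\sigma}:\sum e_jv_j=1\}\). These cells glue to a polyhedral complex \(\Gamma\), which contains the dual complex of \(\cX_0\). Define
\[\trop\colon\Gamma\to V,\quad\trop(v)=\sum v_ja_j,\qquad B=\trop^{-1}(P).\]
The \emph{cells} of \(B\) are the nonempty intersections of an open cell of \(\Gamma\) with the preimage of an open face of \(P\). They stratify \(B\). We write
\[\Lambda_\sigma=\Big\{\sum p_ja_j\ :\ p\in\ZZ^{J_\sigma},\ \sum e_jp_j=0\Big\},\qquad V_\sigma=\Lambda_\sigma\otimes\RR.\]
\end{Definition}

A degeneration is \emph{constant} if \(P\) is of kind (i) or (ii), \(\cX=X\times\Delta\), and \(z\) is pulled back from \(X\). Then \(X_s\) is a fixed variety \(W\), the metric \(g_s\) does not depend on \(s\), and \(B\) is a cone.

\begin{Assumption}\label{ass}
\begin{itemize}
\item[(A1)] At every point of \(\cX_0\), the forms \(d\log t\) and \(d\log z^\xi\) span \(\Omega^1_\cX(\log\cD)\).
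\item[(A2)] For \(v\in\Gamma\), the coordinate of \(v\) along \(H_k\) is at least \(c_k(\trop v)\).
\item[(A3)] If \(b\in B\) lies in the open cell \(\sigma\) and \(\trop(b)\) lies on the \(k\)th facet, then \(H_k\supset D_\sigma\).
\end{itemize}
The cone point of a constant degeneration is exempt from (A3). For this cell we redefine \(W_\sigma\) to be \(W\).
\end{Assumption}

Taking residues in (A1) shows that \(\trop\) is injective on each closed cell, so it is proper with finite fibres. It also shows that the normals \(n_k\) of any divisors \(H_k\) which meet are linearly independent. Hence \(z\) extends to a holomorphic map \(X_s\to M\).

By (A2), we can subtract \(c_k(\trop v)\) from the coordinate of \(v\) along \(H_k\), for every \(k\). This defines a piecewise affine retraction
\[r\colon\Gamma\to B,\qquad\trop\circ\,r=\pi\circ\trop.\]

\begin{thm}\label{thm:main}
Suppose that Assumption \ref{ass} holds and that \(s_0\) is large. Then \(z^*\omega_{s_0}\) is a K\"ahler form on \(X_{s_0}\), and there is a surjective Lagrangian torus fibration \(F\colon X_{s_0}\to B\) with the following properties.
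\begin{enumerate}
\item We have \(\trop\circ F=\mu+O(1/s_0)\), and \(F\) is homotopic to the evaluation map \(\beta\) of Section \ref{sct:eval}.
\item Over an \(n\)-cell of \(B\) contained in the open cell \(\sigma\), the functions \(\langle\trop\circ F,\eta\rangle\) are action coordinates, where \(\eta\) runs over a basis of \(\Lambda_\sigma\).
\item Over a point of a \(d\)-cell of \(B\) contained in the open cell \(\sigma\), the fibre is a principal \(T^d\)-bundle over the skeleton of a Weinstein structure on \(W_\sigma\).
\item For a constant degeneration, \(F\) intertwines a complete Liouville flow on \(W\) with the dilations of the cone \(B\).
\end{enumerate}
\end{thm}
\begin{proof}
This occupies Sections \ref{sct:limit} and \ref{sct:local}.
\end{proof}

\begin{Remark}
Condition (A1) is what removes the curvature obstacle. The leading coefficients of \(t\) and \(z^\xi\) trivialise a power of each normal line bundle over each open stratum. We will see that (A1) can always be achieved by adding generic divisors \(H_k\).
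\end{Remark}

\section{Examples}\label{sct:examples}

\subsection{Example: pairs-of-pants and sch\"on varieties}

A closed subvariety \(W\subset T\) is \emph{sch\"on} if its closure \(X\) in some smooth toric variety is compact and transverse to all torus orbits \cite{Te,LQ}. Then \(Y=X\setminus W\) has simple normal crossings. We write \(\cD(Y)\) for its dual complex. The map \(\trop\) sends \(\Cone(\cD(Y))\) onto the tropical variety of \(W\) with finite fibres \cite{HeK}. It is a homeomorphism if \(X\) meets each orbit in a connected set.

\begin{thm}\label{thm:schon}
Let \(W\subset T\) be sch\"on, with the restriction of a flat invariant K\"ahler form. There is a Lagrangian torus fibration \(F\colon W\to\Cone(\cD(Y))\) such that \(\trop\circ F-\Log\) is bounded. Over the interior of a \(d\)-dimensional cone, each fibre is a \(T^d\)-bundle over the skeleton of the corresponding open stratum.
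\end{thm}
\begin{proof}
Apply Theorem \ref{thm:main} to the constant degeneration with \(P=V\), and rescale by \(s_0\). The logarithmic cotangent bundle of a toric variety is spanned by the forms \(d\log z^\xi\), so transversality gives (A1). The other two conditions are empty.
\end{proof}

\begin{example}
For the pair-of-pants \(\{1+z_1+\cdots+z_{n+1}=0\}\), the base is the cone on the \((n-1)\)-skeleton of an \((n+1)\)-simplex. Over a \(d\)-dimensional cone, the fibres are \(T^d\)-bundles over a skeleton of the pair-of-pants of complex dimension \(n-d\). The case \(n=2\) is treated in \cite[Section 3.1]{EM}.

Complements of essential hyperplane arrangements are also sch\"on \cite{Te}, with connected strata, so they fibre over their Bergman fans. In particular, \(M_{0,n}\) fibres over the moduli space of rational tropical curves.
\end{example}

\subsection{Example: affine varieties}

Every smooth affine variety can be written as \(W=X\setminus Y\), where \(X\) is smooth and projective, \(Y=\bigcup Y_j\) has simple normal crossings, and some divisor \(D=\sum d_jY_j\) with all \(d_j>0\) is ample. For suitable Hermitian metrics, the function \(\psi_0=-\sum d_j\log\|s_j\|\) is strictly plurisubharmonic, where \(s_j\) cuts out \(Y_j\). The \emph{symplectic completion} of \(W\) is the completion of a large sublevel set of \(\psi_0\) \cite[Section 2.3]{EM}.

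\begin{thm}\label{thm:affine}
There is a smooth projective compactification \(X'\to X\) of \(W\), with simple normal crossing boundary \(Y'\), such that the symplectic completion of \(W\) has a Lagrangian torus fibration over \(\Cone(\cD(Y'))\). The fibration intertwines a Liouville flow with the dilations of the cone, and the fibre over the cone point is the skeleton.
\end{thm}
\begin{proof}
Replace \(D\) by a multiple, so that all \(d_j\geq2\) and the divisors \(D\) and \(D-Y_j\) are very ample. Take a general basis of sections of each of them. Regarded as regular functions on \(W\), these sections together define \(z\colon W\to\CC^N\). Let \(H_k\) be the closure of \(\{z_k=0\}\). By Bertini's theorem, \(Y+\sum H_k\) has simple normal crossings. We use the resulting constant degeneration of kind (ii).

\textbf{Condition (A1).} Fix \(p\in X\), and a section \(z_0\) in the basis for \(D\) which does not vanish at \(p\). Consider the ratios \(z_k/z_0\), where \(z_k\) is in the same basis. They immerse the stratum through \(p\), and those which vanish at \(p\) vanish on that whole stratum. So the logarithmic differentials of the remaining ratios span its cotangent space.

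For \(Y_j\ni p\), a section \(z_k\) of \(D-Y_j\) not vanishing at \(p\) gives a form \(d\log(z_k/z_0)\) with a residue along \(Y_j\) only. For \(H_k\ni p\), the form \(d\log(z_k/z_0)\) has a residue along \(H_k\) and along no other \(H_l\). Together these forms span the logarithmic cotangent space of \(X\) at \(p\).

\textbf{Conditions (A2) and (A3).} Write \(v=(v',v'')\), where \(v'_j\) is the coordinate along \(Y_j\) and \(v''_k\) is the coordinate along \(H_k\). Then
\[\trop(v)_k=\delta_k(v')-v''_k,\]
where \(\delta_k\) is a linear form with positive integer coefficients. Thus \(c_k=\max(0,v''_k-\delta_k(v'))\leq v''_k\), which is (A2). The base is \(B=\{v''_k\leq\delta_k(v')\text{ for all }k\}\). Away from the cone point we have \(\delta_k(v')>0\), which gives (A3).

\textbf{The base.} Cut the cone complex \(\Gamma\) along the hyperplanes \(v''_k=\delta_k(v')\). Each resulting cone is the sum of a cone of \(B\) and some of the rays corresponding to the \(H_k\). This sum is a product of lattice cones, because \(v''_k-\delta_k(v')\) is an integral coordinate. Star subdivisions which make \(B\) regular therefore make the whole complex regular.

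By \cite{KKMS}, this subdivision defines a smooth projective toroidal modification \(X'\to X\). It is an isomorphism over \(W\), since the cones with \(v'=0\) are unchanged. The components of \(X'\setminus W\) correspond to the rays of \(B\), so \(B=\Cone(\cD(Y'))\).

\textbf{The completion.} On \(W\), the Liouville form \(\langle m,d\theta\rangle\) equals \(d^c\psi\), where \(d\psi=\sum m_k\,d\rho_k\). Its flow is complete, by Theorem \ref{thm:main} and its proof (see Lemma \ref{lma:skeleton}).

In a small chart centred on \(Y\), consider the vector field which is the sum of \(-|w_j|\partial_{|w_j|}\) over the components of \(Y\). It increases \(\psi_0\) and every \(\rho_k\). The \(m_k\) are nonnegative and not all zero, so it also increases \(\psi\). The convex combinations of \(\psi_0\) and \(\psi\) therefore have no critical points near \(Y\), and their large sublevel sets form a smooth family of Liouville domains. Such a family has symplectomorphic completions \cite[Proposition 11.8]{CE}. Theorem \ref{thm:main} now gives the result.
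\end{proof}

\subsection{Example: projective degenerations}

\begin{lem}\label{lma:proj}
Let \(z_0,\ldots,z_N\) be sections of a line bundle on \(\cX\), with no common zero outside \(\cX_0\). Suppose that the divisor of \(z_k\) is \(H_k\) plus a vertical divisor, and that \(\cD=\cX_0+\sum H_k\) has simple normal crossings. If \(R\) is large, then (A2) and (A3) hold for the degeneration of kind (iii) defined by \([z_0:\cdots:z_N]\). Moreover, \(B\) is compact and deformation retracts onto the dual complex \(\cD(\cX_0)\).
\end{lem}
\begin{proof}
Let \(v''_k\) be the coordinate of \(v\in\Gamma\) along \(H_k\). Modulo \((1,\ldots,1)\), we have
\[\trop(v)_k=q_k:=-v''_k-\delta_k,\]
where \(\delta_k\) is a weighted average of the vertical orders of \(z_k\). Say \(0\leq\delta_k\leq Q\), and take \(R>Q\).

The point \(u=\pi(\trop v)\) has \(u_k=\max(q_k-\kappa,-R)\), where \(\kappa\) is chosen so that \(\sum u_k=0\). Some \(u_k\) is nonnegative, so \(\kappa\leq\max q_k\leq0\). If \(u_k=-R\), then
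\[0\leq c_k=-R+v''_k+\delta_k+\kappa<v''_k.\]
This proves (A2) and (A3).

The base is compact because \(\trop\) is proper, as some \(v''_k\) vanishes on each cell. The points with \(v''=0\) form \(\cD(\cX_0)\), and they lie in \(B\) because \(R>Q\). Since \(B\) is convex in each closed cell of \(\Gamma\), scaling \(v''\) to zero is a deformation retraction.
\end{proof}

\begin{thm}\label{thm:proj}
Let \(\cX\to\Delta\) be a projective semistable degeneration of \(n\)-folds, and let \(\cL\) be relatively ample. Give a smooth fibre \(X\) near \(\cX_0\) any K\"ahler form in the class \(c_1(\cL)\). Then there is a Lagrangian torus fibration \(F\colon X\to B\), where \(B\) is a finite polyhedral complex which deformation retracts onto \(\cD(\cX_0)\). The composite \(X\to\cD(\cX_0)\) is homotopic to the evaluation map, and every \(n\)-simplex of \(\cD(\cX_0)\) is a top cell of \(B\).
\end{thm}
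\begin{proof}
Replace \(\cL\) by a power. We may then assume that \(\cL\) and the bundles \(\cL(-D_j)\), for vertical \(D_j\), are very ample on \(\cX_0\), and that their sections extend from \(\cX_0\) to \(\cX\). Extend a general basis of sections of each, and regard them all as sections \(z_k\) of \(\cL\).

By Bertini's theorem on the strata of \(\cX_0\), the hypotheses of Lemma \ref{lma:proj} hold after shrinking \(\Delta\). The proof of (A1) in Theorem \ref{thm:affine} applies with the vertical components in place of the \(Y_j\). Since the \(H_k\) avoid the zero-dimensional strata of \(\cX_0\), the \(n\)-simplices of \(\cD(\cX_0)\) are top cells.

The class of \(z^*\omega_{s_0}\) is \(2\pi(N+1)R\,c_1(\cL)\). By Moser's theorem, \(X\) is symplectomorphic to \(X_{s_0}\) up to scale. Now apply Theorem \ref{thm:main}. The retraction keeps only the vertical coordinates of \(\beta\), which form the usual evaluation map to \(\cD(\cX_0)\).
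\end{proof}

\begin{Remark}
By semistable reduction \cite{KKMS}, the theorem applies after base change to every polarised degeneration of projective manifolds. If a family in \(\mathbb{CP}^N\) already satisfies (A1) and the hypotheses of Lemma \ref{lma:proj}, then no divisors need be added. In that case \(B\) parametrises the part of its tropical limit lying in \(P\).
\end{Remark}

\section{The limit of the moment map}\label{sct:limit}

\subsection{The evaluation map}\label{sct:eval}

Choose continuous functions \(x_j\geq0\) on \(\cX\setminus\cD\), supported in thin tubular neighbourhoods of the \(D_j\), with \(x_j=-\log|w_j|+O(1)\) in the charts meeting \(D_j\). On \(X_s\) the vertical \(x_j\) sum to \(s+O(1)\). Multiply them by a common factor so that the sum is exactly \(s\).

If the neighbourhoods are thin enough, then \(v=(x_j/s)\) is a continuous map \(X_s\setminus\cD\to\Gamma\). It is a logarithmic version of the evaluation map of \cite{EM}; compare \cite{BJ}. Put \(\beta=r\circ v\).

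\begin{lem}\label{lma:beta}
The map \(\beta\) extends to a map \(X_s\to B\), jointly continuous in the point and in \(s\), and
\[\trop\circ\,\beta=\mu+O(1/s).\]
The coordinate of \(sv\) along \(H_k\) is at least \(-\chi(\ell_k)-O(1)\). The map \(\mu\) is proper on the union of the \(X_s\) over any compact interval of \(s\).
\end{lem}
\begin{proof}
By \eqref{eq:chart}, \(s\trop(v)=\rho+O(1)\). The two estimates now follow from Lemma \ref{lma:toric}(b) and (A2).

Near a point of \(X_s\) lying on some of the \(H_k\), the corresponding coordinates of \(v\) tend to infinity and the others stay bounded. Then \(\pi(\trop v)\) lies on the corresponding facets, and \(r(v)\) does not depend on the large coordinates. So \(\beta\) extends continuously.

Finally, \(\beta\) tends to infinity as we approach \(Y\), and \(\trop\) is proper.
\end{proof}

\begin{lem}\label{lma:metric}
On \(X_s\), the form \(z^*g_s\) dominates a fixed Riemannian metric on \(\cX\), uniformly in \(s\). In particular, \(z\) is an immersion.
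\end{lem}
\begin{proof}
Work near \(p\in\cX_0\). Let \(S\) be the set of \(k\) with \(p\in H_k\), and let \(w_k\) be a local equation for \(H_k\). Choose a basis of characters consisting of elements \(\xi_k\), \(k\in S\), dual to the \(n_k\), \(k\in S\), and of elements \(\xi'_i\) orthogonal to these \(n_k\). Consider the forms
\[d\log t,\qquad d\log z^{\xi'_i},\qquad w_k\,d\log z^{\xi_k}.\]
They span the bundle of forms with logarithmic poles along \(\cD-\sum_{k\in S}H_k\) near \(p\). Indeed, the last ones equal \(dw_k\) at \(p\). By (A1), the others span the subspace of \(\Omega^1_\cX(\log\cD)_p\) with no residue along the \(H_k\). So every smooth 1-form on \(\cX\) is a bounded combination of these forms and their conjugates.

The form \(d\log t\) vanishes on \(X_s\). Up to a constant factor, the squared length of \(d\log z^\xi\) is
\[\langle A\xi,\xi\rangle=|\xi|^2+\sum_k\chi'(\ell_k)\langle\xi,n_k\rangle^2.\]
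By Lemma \ref{lma:beta}, \(\chi(\ell_k)\) is bounded for \(k\notin S\), and hence so is \(\chi'(\ell_k)\). For \(k\in S\), the same lemma gives \(|w_k|\leq Ce^{\chi(\ell_k)}\), so \(|w_k|^2\chi'(\ell_k)\) is bounded. Thus all the spanning forms have bounded length on \(X_s\).
\end{proof}

\subsection{Parallel transport}

Fix a smooth function \(h\) on \(\cX\), to be chosen in Section \ref{sct:proof}. For a constant degeneration, \(h\) is pulled back from \(X\). On the union of the \(X_s\), \(s\geq s_0\), consider the closed 2-form
\[\Omega=z^*(d\mu\wedge d\theta)+d(e^{-\tau}h\,d\tau).\]
Here \(\mu\) is regarded as a function of both \(z\) and \(s\). The form \(\Omega\) restricts to \(z^*\omega_s\) on each \(X_s\). Let \(\cV\) be the vector field in its kernel with \(d\tau(\cV)=1\). Its flow takes fibres to fibres symplectically.

\begin{Proposition}\label{prp:speed}
We have \(d\mu(\cV)=O(1/s)\).
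\end{Proposition}
\begin{proof}
Let \(\cV_0\) be the vector field obtained when \(h=0\). Then \(\cV-\cV_0\) is the Hamiltonian field of \(h\) on \(X_s\) for the form \(dm\wedge d\theta\). It has bounded length by Lemma \ref{lma:metric}, so it contributes \(O(1/s)\) by Lemma \ref{lma:toric}(a).

It remains to treat \(\cV_0\), and by continuity we may work away from \(\cD\). On \(M\times[s_0,\infty)\), the kernel of \(d\mu\wedge d\theta\) is spanned by the vector field \(\cK\) which fixes \(\mu\) and \(\theta\). By \eqref{eq:rho},
\[\cK=\partial_\tau+\Big(m+\sum\chi'(\ell_k)\ell_kn_k\Big)\partial_\rho.\]
The vector \(z_*\cV_0-\cK\) is tangent to \(M\) and symplectically orthogonal to \(X_s\). Since \(X_s\) is complex, it is also orthogonal to \(X_s\) for \(g_s\). It is therefore the shortest of all the vectors \(z_*\zeta-\cK\), where \(\zeta\) is tangent to the union of the \(X_s\) and \(d\tau(\zeta)=1\).

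In a chart \eqref{eq:chart}, take \(\zeta\) to be the Euler field which dilates the coordinates \(-\log|w_j|\) and fixes \(y\) and \(\arg w_j\). It preserves \(\arg t\), and \(\zeta(s)=s\). Since \(|w_j|\log|w_j|\) is bounded, so is \(\zeta(f)\). Hence
\[z_*\zeta=\partial_\tau+(\rho+O(1))\,\partial_\rho+O(1)\,\partial_\theta.\]
The function \(x\chi'(x)\) is bounded, so Lemma \ref{lma:toric}(a) gives \(|z_*\zeta-\cK|=O(1)\). Therefore
\[|d\mu(\cV_0)|=s^{-1}|dm(z_*\cV_0-\cK)|=O(1/s).\qedhere\]
\end{proof}

Since \(\mu\) is proper, the flow of \(\cV\) exists for all time. It gives symplectomorphisms \(\Phi_\tau\colon X_{s_0}\to X_s\), where \(s=e^\tau\).

\begin{Proposition}\label{prp:limit}
The maps \(\beta\circ\Phi_\tau\) converge to a proper continuous map \(F\colon X_{s_0}\to B\), and \(\trop\circ F=\mu\circ\Phi_\tau+O(1/s)\). The map \(F\) is homotopic to \(\beta\). For each \(b\in B\) there is a constant \(C\) such that, for large \(\tau\),
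\begin{equation}\label{eq:trapped}
\dist(\beta(\Phi_\tau x),b)\leq C/s\quad\text{for all }x\in F^{-1}(b).
\end{equation}
\end{Proposition}
\begin{proof}
Integrating Proposition \ref{prp:speed} shows that \(\mu\circ\Phi_\tau\) converges uniformly, with error \(O(1/s)\), to a continuous map \(F_0\). By Lemma \ref{lma:beta}, so does \(\trop\circ\,\beta\circ\Phi_\tau\).

The preimage in \(B\) of a small ball around \(u\in P\) is a disjoint union of small neighbourhoods of the points \(b\in\trop^{-1}(u)\). On each of them, \(\dist(\cdot,b)\leq C|\trop(\cdot)-u|\). Suppose that \(F_0(x)\) is close to \(u\). After a time depending only on the ball, the path \(\beta(\Phi_\tau x)\) stays in one of these neighbourhoods, and this neighbourhood is locally constant in \(x\).

This proves convergence, the estimate \eqref{eq:trapped}, and joint continuity in \((x,\tau)\) up to \(\tau=\infty\). Joint continuity gives the homotopy. The map \(F\) is proper because \(\mu\) is.
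\end{proof}

\begin{Remark}
When \(h=0\), the proof of Proposition \ref{prp:speed} does not use (A1). So the limit \eqref{eq:idea} exists, and is continuous, for every smooth closed subvariety of a torus. We need (A1) in order to control its fibres.
\end{Remark}

\section{Local models}\label{sct:local}

Fix \(b\in B\), lying in the open cell \(\sigma\), and put \(u=\trop(b)\). Let \(S\) be the set of facets containing \(u\). We write \(\mathcal E\) for any error term which is \(O(e^{-cs})\) on compact sets, together with all its derivatives in space and in \(\tau\), for some \(c>0\).

\subsection{Initial degenerations}

Suppose that (A3) holds at \(b\), so that \(S\) can be regarded as a subset of \(J_\sigma\). Let \(N_j\) be the normal bundle of \(D_j\), restricted to \(W_\sigma\). Let \(E\) be the open subset of \(\bigoplus_{j\in J_\sigma}N_j\) on which the components indexed by \(J_\sigma\setminus S\) are nonzero.

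Let \(U\cong\CC^S\times(\CC^*)^{\dim V-|S|}\) be the affine chart of \(M\) determined by \(S\). The leading terms of \(t\) and \(z\) along \(W_\sigma\) define maps \(t_\sigma\colon E\to\CC^*\) and \(z_\sigma\colon E\to U\). The \emph{initial degeneration} at \(b\) is
\[X_b=\{t_\sigma=1\}\subset E.\]
The logarithmic derivatives of \(t_\sigma\) and \(z_\sigma\) have the same coefficients as those of \(t\) and \(z\) along \(W_\sigma\). So the spanning argument in Lemma \ref{lma:metric} shows that \(z_\sigma\) immerses \(X_b\) in \(U\).

Give \(U\) the K\"ahler form defined by \eqref{eq:rho} for the cone \(\{\langle m,n_k\rangle\geq0,\ k\in S\}\). Pull its moment map and its Liouville form \(\langle m,d\theta\rangle\) back to \(X_b\), and call them \(m_b\) and \(\lambda_b\). Let \(h_b\) be the pullback of \(h|_{W_\sigma}\). Let \(Z_b\) be the Liouville field of \(\lambda_b+dh_b\).

At the cone point of a constant degeneration, put \(X_b=W\), \(m_b=m\), \(\lambda_b=\langle m,d\theta\rangle\) and \(h_b=h\). The next lemma then holds with \(\Theta_s\) the identity and with no error terms.

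\begin{lem}\label{lma:model}
There are open embeddings \(\Theta_s\) into \(X_s\), depending smoothly on \(s\) and defined on any given compact subset of \(X_b\) once \(s\) is large, with the following properties.
\begin{itemize}
\item[(a)] In the coordinates given by \(\Theta_s\),
\[m-su=m_b+\mathcal E,\qquad z^*\omega_s=e^{-\tau}d\lambda_b+\mathcal E,\qquad\cV=\partial_\tau+Z_b+\mathcal E.\]
\item[(b)] For each compact \(K\subset X_b\), we have \(\dist(\beta,b)=O(1/s)\) on \(\Theta_s(K)\). Conversely, for each \(C\) there is a compact \(K\) such that, for large \(s\), every point of \(X_s\) with \(\dist(\beta,b)\leq C/s\) lies in \(\Theta_s(K)\).
\end{itemize}
\end{lem}
\begin{proof}
Choose a smooth tubular neighbourhood map \(\Theta\) for \(W_\sigma\) whose normal derivative is the identity, and which takes the hyperplane subbundle \(\{w_j=0\}\) into \(D_j\) for each \(j\in J_\sigma\) \cite[Proposition 4.2]{MTZ}. Precompose it with the map which scales \(N_j\) by \(e^{-sb_j}\), and call the result \(\Theta'_s\). All the \(b_j\) are positive, so in local coordinates
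\[e^{sb_j}w_j\circ\Theta'_s=w_j+\mathcal E,\qquad y\circ\Theta'_s=y+\mathcal E.\]
Since \(\sum e_jb_j=1\) and \(\sum b_ja_j=u\), formula \eqref{eq:chart} gives
\[e^st\circ\Theta'_s=t_\sigma+\mathcal E,\qquad e^{-su}\cdot z\circ\Theta'_s=z_\sigma+\mathcal E.\]
Here \(e^{-su}\in T\) acts by translation. We also have \(h\circ\Theta'_s=h_b+\mathcal E\). By the implicit function theorem, a correction of size \(\mathcal E\) in one vertical factor \(N_j\) turns \(\Theta'_s|_{X_b}\) into an embedding \(\Theta_s\) with image in \(X_s\).

Where \(m-su\) is bounded and \(s\) is large, the facets outside \(S\) do not contribute to \eqref{eq:rho}. So \(m-su\) is exactly the moment map of \(U\), evaluated at \(e^{-su}\cdot z\). Since \(d\mu=d(e^{-\tau}(m-su))\), we obtain
\[\Omega=d\big(e^{-\tau}(\lambda_b+h_b\,d\tau+\mathcal E)\big)=e^{-\tau}\big(d\lambda_b-d\tau\wedge(\lambda_b+dh_b)+\mathcal E\big).\]
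Without the error term, the kernel of this form is spanned by \(\partial_\tau+Z_b\). This proves (a).

For (b), consider points near \(D_\sigma\). They lie in \(\Theta_s(K)\), for some fixed compact \(K\), precisely when
\[x_j\geq sb_j-O(1)\quad(j\in S),\qquad x_j=sb_j+O(1)\quad(j\notin S).\]
Here \(b_j=0\) for \(j\notin J_\sigma\). These conditions say that \(v\) is within \(O(1/s)\) of the set obtained from \(b\) by increasing its coordinates along the \(H_k\), \(k\in S\). The Lipschitz map \(r\) sends this set to \(b\), so \(\dist(\beta,b)=O(1/s)\).

Conversely, if \(\beta=r(v)\) is close to \(b\), then \(\trop\beta\) lies on no facet outside \(S\). So \(v\) is obtained from \(\beta\) by increasing only these coordinates, and it lies in a cell having \(\sigma\) as a face. Thus \(\dist(\beta,b)\leq C/s\) implies the displayed conditions.
\end{proof}

\subsection{The skeleton of an initial degeneration}

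\begin{lem}\label{lma:skeleton}
\begin{itemize}
\item[(a)] The map \(m_b\) is proper and \(dm_b(Z_b)-m_b\) is bounded. Hence \(Z_b\) is complete and its skeleton \(L_b\) is compact.
\item[(b)] There is a strictly plurisubharmonic exhaustion \(\psi_\sigma\) of \(W_\sigma\), independent of \(b\) and \(h\). Its K\"ahler metric is complete and dominates a smooth metric on \(D_\sigma\), and \(|\nabla\psi_\sigma|\to\infty\) at infinity.
\item[(c)] If \(b\) lies in a \(d\)-cell of \(B\), then \(L_b\) is a principal \(T^d\)-bundle over the skeleton of \((W_\sigma,d^c\psi_\sigma+dh)\). Preimages of isotropic submanifolds are isotropic.
\end{itemize}
\end{lem}
\begin{proof}
Let \(x\in X_b\). By Lemma \ref{lma:model}(b), \(\beta(\Theta_sx)\to b\). Lemmas \ref{lma:beta} and \ref{lma:model}(a) then give
\[s\dist(\beta(\Theta_sx),b)\leq C(1+|m_b(x)|)\]
for large \(s\), with \(C\) independent of \(x\). By Lemma \ref{lma:model}(b) again, \(m_b\) is proper.

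Next, \(s\,d\mu(\cV)=dm_b(Z_b)-m_b+\mathcal E\), so Proposition \ref{prp:speed} gives the bound in (a). Thus \(|m_b|\) changes at most exponentially along the flow, and it does grow exponentially once it is large. This proves (a).

At the cone point of a constant degeneration, take \(d\psi_\sigma=\langle m,d\rho\rangle\). Then (c) is trivial, and (b) follows from Lemma \ref{lma:metric} and the last paragraph of this proof.

Otherwise, let
\[T_\sigma=\Big\{g\in(S^1)^{J_\sigma}:\prod g_j^{e_j}=1\Big\}.\]
This is a torus, since some \(e_j\) equals \(1\). It acts on \(X_b\), and \(z_\sigma\) identifies its Lie algebra with \(V_\sigma\). It preserves \(\lambda_b+dh_b\), and its moment map is the orthogonal projection of \(m_b\) to \(V_\sigma\). The Liouville flow multiplies the moment map by \(e^\tau\), so \(L_b\) lies in the zero level \(Q\).

For \(k\in S\) we have \(n_k\in V_\sigma\). So \(\langle m_b,n_k\rangle=0\) on \(Q\), which means that \(w_k=0\). On the locus where all these \(w_k\) vanish, \(m_b\) is the projection of \(\Log z_\sigma\) orthogonal to the \(n_k\). It follows that \(Q\) meets each fibre of \(X_b\to W_\sigma\) in a single \(T_\sigma\)-orbit. Hence \(Q\to W_\sigma\) is a principal bundle for a torus of dimension \(|J_\sigma|-1-|S|\). This number is \(d\), because the \(n_k\), \(k\in S\), are independent vectors of \(V_\sigma\).

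The map \(z_\sigma\) descends to a map \(\bar z\) from \(W_\sigma\) to the quotient of \(T\) by the subtorus generated by \(V_\sigma\). On \(Q\) we have \(m_b=\Log\bar z\in V_\sigma^\perp\). Put \(\psi_\sigma=\frac12|\Log\bar z|^2\). Then \(\lambda_b+dh_b\) restricts on \(Q\) to the pullback of \(d^c\psi_\sigma+dh\). So \(Z_b\) covers the Liouville field of this form, which proves (c).

By (A1), the logarithmic differentials of the characters of \(\bar z\) span the logarithmic cotangent bundle of \(D_\sigma\). So \(\psi_\sigma\) is strictly plurisubharmonic, and its metric dominates a smooth metric on \(D_\sigma\).

In both cases, \(m_b\) defines a proper 1-Lipschitz map on \(W_\sigma\), so the metric is complete. Applying (a) with \(h=0\) gives \(|\nabla\psi_\sigma|\geq|m_b|-C\).
\end{proof}

\subsection{The singular fibres}

\begin{Proposition}\label{prp:fibre}
There is a diffeomorphism from a neighbourhood of \(F^{-1}(b)\) to a neighbourhood of \(L_b\) which takes \(F^{-1}(b)\) onto \(L_b\). At points of the fibre, it identifies the symplectic form with a positive multiple of \(d\lambda_b\).
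\end{Proposition}
\begin{proof}
By \eqref{eq:trapped} and Lemma \ref{lma:model}(b), there is a compact set \(K_0\supset L_b\) with \(\Phi_\tau(F^{-1}(b))\subset\Theta_s(K_0)\) for all large \(\tau\). Conversely, any trajectory of \(\cV\) which eventually stays in \(\Theta_s(K)\), for some compact \(K\), starts in \(F^{-1}(b)\).

Let \(K_1\) be a compact neighbourhood of \(K_0\). Let \(\kappa\) be a compactly supported function on \(X_b\) equal to \(1\) near \(K_1\). In the coordinates \(\Theta_s\), write \(\cV=\partial_\tau+Z_b+E_\tau\). Fix a large time \(\tau_1\). Let \(\varphi_\tau\) and \(\varphi'_\tau\) be the flows of \(\kappa Z_b\) and \(\kappa(Z_b+E_\tau)\), both starting at time \(\tau_1\).

The \(C^k\)-norms of \(\varphi_\tau^{\pm1}\) grow at most like \(e^{C_k(\tau-\tau_1)}\), whereas \(\kappa E_\tau\) decays like \(e^{-ce^\tau}\). The isotopy \(\Psi_\tau=\varphi_\tau^{-1}\circ\varphi'_\tau\) is generated by \(\varphi_\tau^*(\kappa E_\tau)\), and every \(C^k\)-norm of this vector field is integrable in \(\tau\). So \(\Psi_\tau\) converges smoothly to a diffeomorphism \(\Psi\) of \(X_b\). The same estimates give
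\begin{equation}\label{eq:wave}
\dist_{C^1}(\varphi'_\tau,\ \varphi_\tau\circ\Psi)\leq Ce^{-c'e^\tau}\qquad(\tau\geq\tau_1),
\end{equation}
with \(C\) and \(c'>0\) independent of \(\tau_1\).

Identify the fibre with a subset of \(K_0\), using \(\Phi_{\tau_1}\) and \(\Theta_{e^{\tau_1}}\). If \(x\) lies in the fibre, then \(\varphi'_\tau(x)\) is its true trajectory and stays in \(K_0\). By \eqref{eq:wave}, \(\varphi_\tau(\Psi x)\) stays in \(K_1\). It is then a bounded trajectory of \(Z_b\), so \(\Psi x\in L_b\).

Conversely, suppose that \(\Psi x\in L_b\). Then \(\varphi_\tau(\Psi x)\) stays in \(L_b\), so \(\varphi'_\tau(x)\) stays in \(K_1\). It is therefore a true trajectory of \(\cV\), and \(x\) lies in the fibre.

At such a point \(x\), the symplectic form equals \((\varphi'_\tau)^*(e^{-\tau}d\lambda_b+\mathcal E)\) for every \(\tau\geq\tau_1\). At points of \(L_b\) we have \(\varphi_\tau^*d\lambda_b=e^{\tau-\tau_1}d\lambda_b\). Letting \(\tau\to\infty\) and using \eqref{eq:wave}, we find that the symplectic form at \(x\) is \(e^{-\tau_1}\Psi^*d\lambda_b\).
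\end{proof}

\subsection{The smooth fibres}

\begin{Proposition}\label{prp:smooth}
Over an \(n\)-cell of \(B\), the map \(F\) is a smooth submersion with Lagrangian fibres, and its action coordinates are as in Theorem \ref{thm:main}(2).
\end{Proposition}
\begin{proof}
If \(b\) lies in an \(n\)-cell, then \(S\) is empty and \(D_\sigma\) is a point. In a chart \eqref{eq:chart} centred there, put
\[p_j=-\frac{\log|w_j|}{s},\qquad\vartheta_j=-\arg w_j.\]
Then \((p,\vartheta)\in\sigma\times T_\sigma\) are coordinates on \(X_s\). Restrict \(p\) to a small compact neighbourhood of \(b\). There \(m=\rho\), and every \(w_j\) is exponentially small. Writing \(f(0)=\rho_0+i\theta_0\), we have
\[\mu=\sum p_ja_j+\rho_0/s+\mathcal E,\qquad\theta=\sum\vartheta_ja_j+\theta_0+\mathcal E,\qquad h=h(0)+\mathcal E.\]
Translate \(p\) by \(O(1/s)\) so as to absorb the component of \(\rho_0/s\) in \(V_\sigma\). The remaining component pairs to zero with \(\sum a_j\,d\vartheta_j\). Hence
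\[\Omega=\sum_{i,j}\langle a_i,a_j\rangle\,dp_i\wedge d\vartheta_j+\mathcal E,\qquad\cV=\partial_\tau+\mathcal E.\]

By Proposition \ref{prp:limit}, all trajectories starting over a smaller neighbourhood of \(b\) lie in this region after a fixed time. So \((p,\vartheta)\circ\Phi_\tau\) converges smoothly to a map \((F,\vartheta_\infty)\). This map pulls \(\sum\langle a_i,a_j\rangle\,dp_i\wedge d\vartheta_j\) back to the symplectic form, and it is an open embedding. Both claims follow.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sct:proof}

It remains to choose \(h\). Consider the finitely many open cells \(\sigma\) which meet \(B\). The corresponding \(W_\sigma\) are pairwise disjoint. We treat them in order of increasing dimension, starting from \(h=0\).

By Lemma \ref{lma:skeleton}(b), any smooth function on \(\cX\) restricts to a bounded function on \(W_\sigma\) with bounded gradient. Lemma \ref{lma:smale} therefore gives a compactly supported function on \(W_\sigma\) which, added to \(h\), makes \(d^c\psi_\sigma+dh\) a Morse--Smale Weinstein structure. Extend this function to \(\cX\), with support disjoint from the strata already treated, and add it to \(h\). For a constant degeneration, extend it to \(X\) and pull back.

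With this choice, the skeleton of each \(W_\sigma\) is nonempty, connected and stratified by isotropic cells. By Lemma \ref{lma:skeleton}(c) and Proposition \ref{prp:fibre}, each fibre of \(F\) is nonempty, connected and stratified by isotropic submanifolds, and it has the form stated in (3).

The complex \(B\) has pure dimension \(n\). Indeed, suppose that (A3) holds at \(b\). If \(S\neq\emptyset\), we reach a larger cell by decreasing a coordinate along some \(H_k\), \(k\in S\). If \(S=\emptyset\) and \(\dim W_\sigma>0\), then \(W_\sigma\) is noncompact, so \(\sigma\) is a face of a larger cell, which meets \(B\) near \(b\). The cone point of a constant degeneration lies in the closure of every cell.

Propositions \ref{prp:limit} and \ref{prp:smooth} now show that \(F\) is a Lagrangian torus fibration satisfying (1) and (2).

Finally, for a constant degeneration, \(\Phi_\tau\) is the Liouville flow of \(\langle m,d\theta\rangle+dh\) for time \(\tau-\log s_0\). The map \(s\beta\colon W\to B\) does not depend on \(s\). So \(F=\lim\beta\circ\Phi_\tau\) satisfies (4). \qed

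\appendix
\section{Morse--Smale Liouville forms}\label{app}

\begin{lem}\label{lma:smale}
Let \(\psi\) be a strictly plurisubharmonic exhaustion of a connected complex manifold \(W\). Suppose that its K\"ahler metric is complete and that \(|\nabla\psi|\to\infty\) at infinity. Let \(h\) be a bounded smooth function with bounded gradient. Then there is a compactly supported function \(f\) such that the Liouville field of \(d^c\psi+d(h+f)\) is Morse--Smale and gradient-like for an exhausting Morse function with finitely many critical points. Its skeleton is nonempty, connected and stratified by isotropic cells.
\end{lem}
\begin{proof}
\textbf{Making it gradient-like.} By completeness, there are functions \(0\leq\kappa\leq1\) with \(|d\kappa|\leq1\) which vanish on any given compact set and equal \(1\) outside a larger one. The bound on \(|d(\kappa h)|\) does not depend on this choice. So we can arrange that \(|\nabla\psi|>|d(\kappa h)|\) on the support of \(\kappa\). Replace \(h\) by \(\kappa h\). The Liouville field is now gradient-like for \(\psi\), and it equals \(\nabla\psi\) near the critical locus.

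\textbf{Making it Morse.} Perturb \(\psi\) slightly, on a compact set away from the support of \(h\), to a strictly plurisubharmonic Morse function \(\psi'\). Let \(\lambda_t\) be the linear path from \(d^c\psi+dh\) to \(d^c\psi'+dh\). Define \(\zeta_t\) by \(\iota_{\zeta_t}d\lambda_t=-\dot\lambda_t\), and let \(g_t\) be its flow. Then
\[\frac{d}{dt}g_t^*\lambda_t=d\big(g_t^*(\lambda_t(\zeta_t))\big).\]
So \(g_1^*\lambda_1\) differs from \(\lambda_0\) by the differential of a compactly supported function. Its Liouville field \(Z\) has hyperbolic zeros and is gradient-like for \(\psi'\circ g_1\).

\textbf{Making it Morse--Smale.} Adding \(df\) to the Liouville form adds the Hamiltonian field of \(f\) to \(Z\). Take \(f\) small, and supported in a large compact set minus small neighbourhoods of the zeros. The usual Sard--Smale argument gives transversality for generic \(f\), provided the following holds. Along a connecting trajectory \(\gamma\), no nonzero flow-invariant covector field annihilates all these perturbations.

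Such a covector field has the form \(\omega(\zeta,\cdot)\) with \(\zeta=e^{-\tau}d\varphi_\tau(\zeta_0)\), where \(\varphi_\tau\) is the flow of \(Z\). Its pairing with the perturbation is \(\pm\int df(\zeta)\,d\tau\). If \(\zeta\) is not tangent to \(\gamma\), a suitable \(f\) vanishing along \(\gamma\) makes this nonzero. Otherwise \(\zeta=ce^{-\tau}\dot\gamma\) with \(c\neq0\). The pairing is then \(\pm c\int e^{-\tau}f(\gamma)\,d\tau\), which can also be made nonzero.

\textbf{The skeleton.} It is the union of the stable manifolds of the zeros, which are isotropic \cite[Proposition 11.9]{CE}. By transversality, the union of those of dimension at most \(d\) is closed, so they form a stratification. The skeleton is the decreasing intersection of the images of a large sublevel set under the backward flow. These images are compact and connected, so the skeleton is nonempty and connected.
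\end{proof}

\end{document}
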